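\documentclass[12pt]{article}

\usepackage{amsthm,amssymb,amsmath}
\usepackage{times}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\DC}{\mathcal C_n}
\newcommand{\KL}{\mathrm D_{\mathrm{KL}}}
\newcommand{\W}{\mathrm W_1}
\newcommand{\Comp}{\mathcal D}
\newcommand{\Rad}{\mathcal B}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\DTC}{\mathrm{DTC}}
\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hth}{\hat\theta}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Optimal dimension-free structure theorems for measures of low gradient complexity}
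\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\nu$ be a measure on $\{-1,1\}^n$ and let $b$ be the Rademacher width of the set of gradients of its log-density. We show that for every $0<s\le b$, the measure $\nu$ is a mixture of at most $e^s$ components, each of which \textbf{i.} has density between $e^{-s}$ and $e^s$ with respect to $\nu$ and \textbf{ii.} is within relative entropy $O(b^2/s)$ of a product measure that maximizes the mean-field functional up to an error of $3b$. This improves the structure theorems of Eldan and of Austin in several ways: 1.~The bounds do not involve the dimension. 2.~There are no exceptional components. 3.~The trade-off between the two bounds is optimal. We also find the optimal rate for decompositions into linear tilts, and show that these cannot attain the dimension-free bounds. Finally, with no complexity assumption, we show that the cost of decomposing a measure into near-product measures is determined, within a factor of $5$, by the mutual information across a random bipartition of the coordinates.
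\end{abstract}

\tableofcontents

\section{Introduction}

How many product measures are needed to describe a Gibbs measure on the cube $\DC=\{-1,1\}^n$, and how accurate can the description be? Following the work of Chatterjee and Dembo \cite{CD} on nonlinear large deviations, Eldan \cite{Eldan} showed that the answer is governed by the width of the set of gradients of the Hamiltonian. When this width is $o(n)$, the measure is a mixture of small perturbations of itself, most of which are close to product measures. Eldan and Gross \cite{EG} related these product measures to the mean-field equation, and Austin \cite{AustinGibbs} found a different decomposition, in which closeness is measured by relative entropy.

The errors in all of these theorems contain a power of the dimension. For the partition function alone, this power is known to be unnecessary: Augeri \cite{Augeri21} proved that the error of the mean-field approximation is at most a constant multiple of the width. Our main theorem gives a bound of the same quality for the measure itself, and we prove that it is optimal. We also give a condition for this kind of mean-field behavior which is both necessary and sufficient.

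\subsection{Main structure theorems}

We begin with some notation. Let $\mu$ be the uniform measure on $\DC$. Let $\nu$ be a probability measure on $\DC$ with full support, and set $f=\log\frac{d\nu}{d\mu}$. The discrete gradient $\nabla f(x)$ has coordinates $\partial_if(x)=\frac12\bigl(f(x^{i\to1})-f(x^{i\to-1})\bigr)$, where $x^{i\to a}$ is $x$ with its $i$-th coordinate set to $a$. Let
$$
K=\mathrm{Conv}\{\nabla f(x):x\in\DC\},\qquad
\Rad(\nu)=\EE\max_{v\in K}\langle v,\sigma\rangle,\qquad
\Comp(\nu)=\EE\max_{v\in K\cup\{0\}}\langle v,\Gamma\rangle,
$$
where $\sigma\sim\mu$ and $\Gamma$ is a standard Gaussian vector. The quantity $\Comp(\nu)$ is the complexity of \cite{Eldan}, and $\Rad(\nu)$ is the one used in \cite{Augeri21}. Writing $\Gamma_i=|\Gamma_i|\sigma_i$ and applying Jensen's inequality gives $\Rad(\nu)\le\sqrt{\pi/2}\,\Comp(\nu)$.

We write $\KL$ for relative entropy, $H$ and $I$ for entropy and mutual information, and $\W$ for the transportation distance with respect to the Hamming metric. Marton's inequality \cite{Marton} states that
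\begin{equation}\label{eq:marton}
\W(\rho,\xi)^2\le\tfrac n2\,\KL(\rho\Vert\xi)\qquad\text{whenever $\xi$ is a product measure.}
\end{equation}
The \emph{total correlation} $\TC(\rho)$ is the relative entropy of $\rho$ with respect to the product of its marginals.

A \emph{decomposition} of $\nu$ is a representation $\nu=\int\nu_y\,d\pi(y)$ as a mixture of probability measures. Let $Y\sim\pi$ and, given $Y$, let $X\sim\nu_Y$. The \emph{entropy loss} of the decomposition is
$$
I(X;Y)=H(\nu)-\int H(\nu_y)\,d\pi(y)=\int\KL(\nu_y\Vert\nu)\,d\pi(y).
$$
For $\theta\in\RR^n$, the \emph{tilt} $\tau_\theta\nu$ is the probability measure proportional to $e^{\langle\theta,x\rangle}d\nu(x)$.

The main theorem of \cite{Eldan} reads as follows. For $\alpha>1$ and $0<\eps<\frac18\log(4n/\Comp(\nu))^{-1/2}$, there is a decomposition $\nu=\int\tau_\theta\nu\,d\pi(\theta)$ with $\|\theta\|_2\le\eps\sqrt n$, $\|\theta\|_\infty\le1$ and entropy loss at most $2\eps n$, such that outside a set of $\pi$-measure $\frac1\alpha+\frac1n$ there are product measures $\xi_\theta$ with
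\begin{equation}\label{eq:eldan}
\W(\tau_\theta\nu,\xi_\theta)\le16\sqrt{\alpha n\Comp(\nu)/\eps}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ for which the following holds. Let $b=\Rad(\nu)$ and $0<s\le b$. Then there are a decomposition $\nu=\sum_{j=1}^Np_j\nu_j$ with $N\le e^s$ and product measures $\xi_1,\dots,\xi_N$ such that, for every $j$,
\begin{align}
\Bigl|\log\frac{d\nu_j}{d\nu}(x)\Bigr|&\le s\qquad\forall x\in\DC,\label{eq:m1}\\
\KL(\nu_j\Vert\xi_j)&\le Cb^2/s,\label{eq:m2}\\
\KL(\xi_j\Vert\nu)&\le3b.\label{eq:m3}
\end{align}
In particular, the entropy loss is at most $s$, and $\W(\nu_j,\xi_j)\le b\sqrt{Cn/(2s)}$ for every $j$.
\end{theorem}

The case to keep in mind is $s=b$. There are then at most $e^b$ components, and each one is within relative entropy $O(b)$, and transportation distance $O(\sqrt{nb})$, of a product measure. (If $b=0$, then $\nu$ is itself a product measure.)

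\begin{remark}
Write $D=\Comp(\nu)$. For perturbations of size $s=\eps n$, the bound \eqref{eq:eldan} is of order $n\sqrt{D/s}$, which is trivial unless $s\gg D$. Theorem \ref{thm:main} gives $O(\sqrt{nD})$ already at $s=D$, and is nontrivial as soon as $s\gg D^2/n$.

The closest earlier bound in relative entropy is \cite[Corollary A$'$]{AustinGibbs}. Combined with Sudakov's inequality, it partitions the cube into $e^s$ parts, on which $\nu$ is on average within $O(s+D\sqrt{n/s})$ of a product measure. This is at best of order $n^{1/3}D^{2/3}$, whereas \eqref{eq:m2} gives $O(D)$ for every component.
\end{remark}

\begin{remark}
If $d\nu\propto e^Fd\mu$, then $\KL(\xi\Vert\nu)=\log\int e^Fd\mu-\bigl(\int Fd\xi-\KL(\xi\Vert\mu)\bigr)$. So \eqref{eq:m3} says that every $\xi_j$ attains the free energy up to an error of $3b$. The existence of one product measure with error $O(b)$ is the mean-field bound of \cite{Augeri21}.
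\end{remark}

The product measures can also be taken to solve the mean-field equation approximately. For $m\in[-1,1]^n$, let $\xi^m$ be the product measure with barycenter $m$, and extend $f$ to $[-1,1]^n$ multilinearly by $f(m)=\int fd\xi^m$. Scalar functions act on vectors entrywise.

\begin{corollary}\label{cor:crit}
Take $s=b$ in Theorem \ref{thm:main}. For every $j$ there is $m_j\in(-1,1)^n$ with
$$
\|m_j-\tanh\nabla f(m_j)\|_2\le\sqrt{6b},\qquad\KL(\xi^{m_j}\Vert\nu)\le3b,\qquad\W(\nu_j,\xi^{m_j})\le C'\sqrt{nb},
$$
where $C'$ is a universal constant.
\end{corollary}

In \cite{EG}, the $\ell_1$-error in this equation is of order $\Comp(\nu)^{1/4}n^{3/4}$ for most components, with a constant that depends on the Lipschitz constants of $f$ and $\nabla f$. Here it is at most $\sqrt{6nb}$ for all components, with no regularity assumption.

The measures $\nu_j$ are not tilts of $\nu$. If one insists on tilts, the following holds.

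\begin{theorem}\label{thm:tilt}
For every $\eps>0$ there is a decomposition $\nu=\int\tau_\theta\nu\,d\pi(\theta)$, with $\pi$ supported on $\{-\eps,\eps\}^n$ and entropy loss at most $\eps^2n/2$, such that
$$
\int\TC(\tau_\theta\nu)\,d\pi(\theta)\le(1+\coth\eps)\,\Rad(\nu).
$$
\end{theorem}

By \eqref{eq:marton} and Markov's inequality, this implies \eqref{eq:eldan} for all $\eps\le1$, with $2$ in place of $16$. It also replaces transportation distance by relative entropy, Gaussian width by Rademacher width, and the entropy loss $2\eps n$ by $\eps^2n/2$.

\subsection{Optimality}

Neither of the two theorems can be improved beyond constants, even if one only asks for closeness on average and in transportation distance.

\begin{theorem}\label{thm:sharp}
There is a universal constant $C$ for which the following holds. Let $k\ge1$ and $L\ge C$ be integers, and let $n=kL$. For a decomposition $\nu=\int\nu_y\,d\pi(y)$ and any measurable family of product measures $\xi_y$, write $W=\int\W(\nu_y,\xi_y)\,d\pi(y)$.
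\begin{enumerate}[label=(\alph*)]
\item There is a measure $\nu$ with $\Comp(\nu)\le Ck$ such that $W\ge\sqrt{nk}/48$ for every decomposition with entropy loss at most $n/8$.
\item For every $30\le\lambda\le\sqrt L/2$, there is a measure $\nu$ with $\Comp(\nu)\le3k\lambda$ such that
$$W\ge\lambda\sqrt{nk}/30$$
for every decomposition with entropy loss at most $k$, and also for every decomposition into tilts with $\int\|\tanh\theta\|_2^2\,d\pi(\theta)\le n/(2\lambda^2)$.
\end{enumerate}
\end{theorem}

Let $\beta$ denote the stated bound on the complexity. Part (a) shows that the distance $\sqrt{n\beta}$ cannot be reduced by taking $s$ beyond $\beta$, even as far as $n/8$. With $s=k$ and $\eps=1/(\sqrt2\lambda)$, part (b) gives
$$
W\ge\tfrac1{90}\,\beta\sqrt{n/s}\qquad\text{and}\qquad W\ge\tfrac1{62}\sqrt{n\beta/\eps}
$$
for decompositions with entropy loss at most $s$ and for tilts with $\|\theta\|_2\le\eps\sqrt n$, respectively. As $k,L,\lambda$ vary, this covers the ranges $\max(1,\beta^2/n)\lesssim s\lesssim\beta$ and $\max(1/\beta,\beta/n)\lesssim\eps\lesssim1$ up to constant factors. By \eqref{eq:marton}, the relative entropy bounds of Theorems \ref{thm:main} and \ref{thm:tilt} are optimal in these ranges as well.

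\begin{remark}
Theorem \ref{thm:main} becomes false if the components are required to be tilts. Take $L\ge8\lambda^3$ in part (b), and let $b=\Rad(\nu)\le4k\lambda$. A tilt with $|\log(d\tau_\theta\nu/d\nu)|\le b$ satisfies $\|\tanh\theta\|_2^2\le\|\theta\|_1\le b\le n/(2\lambda^2)$. Any decomposition into such tilts therefore has $W\ge\sqrt{\lambda nb}/60$, and $\lambda$ may be arbitrarily large.
\end{remark}

\subsection{A necessary and sufficient condition}

Low complexity is sufficient for a good decomposition, but not necessary. We now identify a quantity that is both. Let $\mathcal A$ be a finite set, let $\nu$ be any probability measure on $\mathcal A^n$ and let $X\sim\nu$. Define
$$
\Cut(\nu)=2^{-n}\sum_{S\subseteq[n]}I(X_S;X_{S^c}).
$$

\begin{theorem}\label{thm:cut}
Every probability measure $\nu$ on $\mathcal A^n$ has a decomposition with
$$
\int\KL(\nu_y\Vert\nu)\,d\pi(y)\le2\,\Cut(\nu)\qquad\text{and}\qquad\int\TC(\nu_y)\,d\pi(y)\le3\,\Cut(\nu).
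$$
Conversely, for every decomposition of $\nu$, the sum of these two integrals is at least $\Cut(\nu)$.
\end{theorem}

One always has $\Cut(\nu)\le\DTC(\nu)$, where $\DTC(\nu)=H(X)-\sum_iH(X_i\mid X_{-i})$ is the dual total correlation and $X_{-i}=(X_j)_{j\ne i}$. Austin \cite[Theorem A]{AustinDTC} proved that if $\DTC(\nu)\le\delta^3n$, then $\nu$ has a decomposition with entropy loss at most $\DTC(\nu)$ whose components are on average within transportation distance $2\delta n$ of product measures. For finite alphabets, and at the price of a factor $2$ in the entropy loss, Theorem \ref{thm:cut} improves this distance to $\sqrt{3/2}\,\delta^{3/2}n$, and provides a dimension-free bound in relative entropy. On the cube we have $\DTC(\nu)\le2\Rad(\nu)$ (Remark \ref{rem:dtc}), so Theorem \ref{thm:cut} also gives an averaged form of \eqref{eq:m1} and \eqref{eq:m2} at the scale $s\approx b$, with explicit constants.

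\subsection{Two example applications}

Consider an Ising model $d\nu\propto\exp(\frac12\langle x,Jx\rangle+\langle h,x\rangle)d\mu$, where $J$ is symmetric with zero diagonal. Then $\nabla f(x)=Jx+h$, so $\Rad(\nu)=\EE\|J\sigma\|_1\le\sqrt n\|J\|_{\mathrm{HS}}$. If $J$ is $1/d$ times the adjacency matrix of a $d$-regular graph, we conclude that for any external field, $\nu$ is a mixture of at most $e^{n/\sqrt d}$ measures, each within relative entropy $O(n/\sqrt d)$ of a product measure.

An exponential random graph on $q$ vertices, with fixed subgraphs and coefficients, has complexity $O(q^{3/2})$ by \cite[Section 5]{Eldan}. By Theorem \ref{thm:main}, it can be coupled with a mixture of $\exp(O(q^{3/2}))$ random graphs with independent edges so that the two differ in $O(q^{7/4})$ edges in expectation. The corresponding bound in \cite{Eldan} is $O(\eps^{-1/3}q^{11/6})$ edges, for an entropy allowance of order $\eps q^2$.

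\subsection{Approach}

Given a point $x\in\DC$, we fit to it by maximum likelihood a product measure whose external field $\hth(x)$ lies in $K$. The fitted likelihood dominates $\nu(x)$, and its total mass is at most $e^{2b}$. These two facts are essentially due to Augeri \cite{Augeri20,Augeri21}. We reprove them in a form that also controls the free energy of the fitted measure.

We then cut the cube into cells on which $\hth$ is nearly constant, in the spirit of the partition by gradients in \cite{AustinGibbs}. On each cell we must bound a term $\EE\langle\hth(Z)-\theta,Z-\tanh\theta\rangle$. Bounding it pointwise costs the $\ell_1$-diameter of the cell, and brings in the dimension. The new step is to split $Z-\tanh\theta$ into martingale differences and a predictable part. The first contributes at most $2b$. The squared Euclidean norm of the second is controlled by the very relative entropy that we are estimating. As a result, we pay only the square of the $\ell_2$-diameter, which is exactly what Sudakov's inequality controls.

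For Theorem \ref{thm:tilt} we follow the idea of \cite{Eldan}, correlating the gradient with the noise that drives the decomposition. We replace the diffusion by a single noisy observation of $X$, in line with the interpretation of stochastic localization in \cite{EAM}. Theorem \ref{thm:cut} starts, like \cite{AustinDTC}, from conditioning on a subset of the coordinates, but conditions on a resampled copy of each side of a cut.

\section{The dimension-free decomposition}

In this section we prove Theorem \ref{thm:main} and Corollary \ref{cor:crit}. The measure $\nu$ is fixed and $b=\Rad(\nu)$.

\subsection{Some preliminary definitions}

For $\theta\in\RR^n$ let $\mu_\theta=\tau_\theta\mu=\xi^{\tanh\theta}$. Its density with respect to $\mu$ is $\exp(\langle\theta,x\rangle-\Lambda(\theta))$, where $\Lambda(\theta)=\sum_i\log\cosh\theta_i$. The Legendre transform of $\Lambda$ is $\Lambda^*(m)=\KL(\xi^m\Vert\mu)$. Thus $\langle\theta,m\rangle\le\Lambda(\theta)+\Lambda^*(m)$, with equality when $m=\tanh\theta$. We also have
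\begin{equation}\label{eq:klprod}
\KL(\xi^m\Vert\nu)=\Lambda^*(m)-f(m).
\end{equation}
The gradient of the multilinear extension is $\nabla f(m)=\int\nabla f\,d\xi^m$, which lies in $K$. Consequently,
\begin{equation}\label{eq:mvt}
f(x)-f(m)\le\max_{v\in K}\langle v,x-m\rangle,\qquad\forall x,m\in[-1,1]^n.
\end{equation}

If $Z$ is a random point of $\DC$ with law $\rho$, its \emph{predictor} is the random vector $M$ with coordinates $M_i=\EE[Z_i\mid Z_{<i}]$, where $Z_{<i}=(Z_1,\dots,Z_{i-1})$. The chain rule, together with Pinsker's inequality in each coordinate, gives for $m\in(-1,1)^n$
\begin{equation}\label{eq:chain}
\KL(\rho\Vert\xi^m)=\EE\,\KL(\xi^M\Vert\xi^m)\ge\tfrac12\EE\|M-m\|_2^2.
\end{equation}
In particular, $\KL(\rho\Vert\mu)=\EE\Lambda^*(M)$.

The complexity assumption enters through two standard lemmas, whose proofs are in the appendix. We write $B_1,B_2$ for the unit balls of $\ell_1^n$ and $\ell_2^n$.

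\begin{lemma}\label{lem:mart}
Let $Z$ be a random point of $\DC$ with predictor $M$, and suppose that $\|Z-M\|_\infty\le c$ almost surely. (One can always take $c=2$.) Then $\EE\max_{v\in K}\langle v,Z-M\rangle\le cb$.
\end{lemma}

\begin{lemma}\label{lem:cover}
The Euclidean diameter of $K$ is at most $4b$. Moreover, there is a universal constant $C_0$ such that for every $t>0$, the set $K$ has a partition into at most $e^t$ parts, with
$$
v-v'\in C_0b\,B_1+\frac{C_0b}{\sqrt t}\,B_2\qquad\text{whenever $v,v'$ lie in the same part.}
$$
\end{lemma}

\subsection{Two main steps towards the proof}

For $x\in\DC$, let $\hth(x)$ be the unique maximizer over $\theta\in K$ of the strictly concave function $\langle\theta,x\rangle-\Lambda(\theta)$. The first step compares $\nu$ with the fitted likelihood.

\begin{proposition}\label{prop:step1}
For every $x\in\DC$,
\begin{equation}\label{eq:dom}
\nu(x)\exp\bigl(\KL(\mu_{\hth(x)}\Vert\nu)\bigr)\le\mu_{\hth(x)}(x).
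\end{equation}
Moreover, $\sum_{x\in\DC}\mu_{\hth(x)}(x)\le e^{2b}$.
\end{proposition}

The second step says that a measure is close to a product if it is not too far from $\nu$ and $\hth$ varies little on its support.

\begin{proposition}\label{prop:step2}
Let $\theta\in\RR^n$ and $r_1,r_2\ge0$. Let $\rho$ be a probability measure on $\DC$ such that $\hth(x)-\theta\in r_1B_1+r_2B_2$ for all $x$ in the support of $\rho$. Then
$$
\KL(\rho\Vert\mu_\theta)\le2\KL(\rho\Vert\nu)+4b+4r_1+2r_2^2.
$$
\end{proposition}

We first deduce the main theorem from these propositions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:cover} with $t=s/3$ and pull the partition back by $\hth$. This divides $\DC$ into at most $e^{s/3}$ cells. Let $P_1,\dots,P_N$ be the cells of $\nu$-measure at least $e^{-s}$, and let $R$ be the union of the others. Setting $\kappa=e^{-2s/3}$, we have $\nu(R)\le\kappa<1$, so $1\le N\le e^s$.

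\emph{The product measures.} Choose $x_j\in P_j$ which minimizes $\KL(\mu_{\hth(x)}\Vert\nu)$ over $x\in P_j$, and let $\xi_j=\mu_{\hth(x_j)}$. Summing \eqref{eq:dom} over $P_j$ gives
$$
\nu(P_j)\exp\bigl(\KL(\xi_j\Vert\nu)\bigr)\le e^{2b}.
$$
Hence $\KL(\xi_j\Vert\nu)\le2b+s\le3b$, which is \eqref{eq:m3}.

\emph{The components.} We share the set $R$, together with a small multiple of the rest of $\nu$, among all the components. Let $\delta=\nu(R)+\kappa\nu(R^c)$, so that
$$
\kappa\le\delta\le2\kappa\le3/s\qquad\text{and}\qquad1-\delta=(1-\kappa)\nu(R^c).
$$
Define probability measures $\rho_0,\dots,\rho_N$ by $d\rho_0=\delta^{-1}(\mathbf 1_R+\kappa\mathbf 1_{R^c})d\nu$ and $\rho_j=\nu(\cdot\mid P_j)$ for $j\ge1$. Set
$$
\nu_j=(1-\delta)\rho_j+\delta\rho_0,\qquad p_j=\nu(P_j)/\nu(R^c).
$$
The density of $\sum_jp_j\nu_j$ with respect to $\nu$ is $(1-\kappa)\mathbf 1_{R^c}+\mathbf 1_R+\kappa\mathbf 1_{R^c}=1$, so this is a decomposition of $\nu$. Outside $P_j$, the density $d\nu_j/d\nu$ equals $\kappa$ or $1$. On $P_j$, it equals $(1-\delta)/\nu(P_j)+\kappa$, which lies between $\kappa$ and $1/\nu(P_j)\le e^s$ because $\delta\ge\kappa$. This proves \eqref{eq:m1}.

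\emph{Closeness to the product measures.} We have $\KL(\rho_j\Vert\nu)=-\log\nu(P_j)\le s$. Proposition \ref{prop:step2}, applied with $\theta=\hth(x_j)$, $r_1=C_0b$ and $r_2=C_0b\sqrt{3/s}$, gives
$$
\KL(\rho_j\Vert\xi_j)\le2s+4b+4C_0b+6C_0^2b^2/s.
$$
We also have $\KL(\rho_0\Vert\nu)\le\log(1/\delta)\le s$. Since $K$ has diameter at most $4b$, the same proposition with $r_1=0$ and $r_2=4b$ gives
$$
\KL(\rho_0\Vert\xi_j)\le2s+4b+32b^2.
$$
Finally, we use the convexity of relative entropy, the bound $\delta\le\min(1,3/s)$, and $s\le b\le b^2/s$, to get
$$
\KL(\nu_j\Vert\xi_j)\le\KL(\rho_j\Vert\xi_j)+\delta\,\KL(\rho_0\Vert\xi_j)\le(108+4C_0+6C_0^2)\,b^2/s.
$$
This is \eqref{eq:m2}. The last assertions of the theorem follow from \eqref{eq:m1} and \eqref{eq:marton}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:crit}]
Let $z_j$ be the barycenter of $\xi_j$, and let $m_j$ minimize
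$$
m\mapsto\Lambda^*(m)-f(m)+\tfrac12\|m-z_j\|_2^2
$$
over $[-1,1]^n$. Comparing with $m=z_j$ and using \eqref{eq:klprod} and \eqref{eq:m3}, we see that $\KL(\xi^{m_j}\Vert\nu)\le3b$ and $\|m_j-z_j\|_2^2\le6b$. The gradient $\nabla\Lambda^*=\artanh$ blows up at the boundary, so $m_j$ is an interior point and
$$
\artanh m_j-\nabla f(m_j)=z_j-m_j.
$$
Since $\tanh$ is $1$-Lipschitz, the first claim follows. The last one follows from Theorem \ref{thm:main} and $\W(\xi_j,\xi^{m_j})=\frac12\|z_j-m_j\|_1\le\frac12\sqrt{6nb}$.
\end{proof}

\subsection{The first step: the fitted likelihood}

\begin{proof}[Proof of Proposition \ref{prop:step1}]
Fix $x$, and write $\theta=\hth(x)$ and $m=\tanh\theta$. Since $K$ is convex, the optimality of $\theta$ implies $\langle v-\theta,x-m\rangle\le0$ for all $v\in K$. By \eqref{eq:mvt} and \eqref{eq:klprod},
\begin{align*}
f(x)\le f(m)+\langle\theta,x-m\rangle
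&=\Lambda^*(m)-\KL(\mu_\theta\Vert\nu)+\langle\theta,x-m\rangle\\
&=\langle\theta,x\rangle-\Lambda(\theta)-\KL(\mu_\theta\Vert\nu).
\end{align*}
Exponentiating gives \eqref{eq:dom}.

Next, let $\Sigma=\sum_x\mu_{\hth(x)}(x)$. Let $Z$ have the law $\rho(x)=\mu_{\hth(x)}(x)/\Sigma$, and let $M$ be its predictor. Then
\begin{align*}
\log\Sigma&=\EE\bigl[\langle\hth(Z),Z\rangle-\Lambda(\hth(Z))\bigr]-\KL(\rho\Vert\mu)\\
&=\EE\langle\hth(Z),Z-M\rangle+\EE\bigl[\langle\hth(Z),M\rangle-\Lambda(\hth(Z))-\Lambda^*(M)\bigr].
\end{align*}
The first term is at most $2b$ by Lemma \ref{lem:mart}, and the second is nonpositive.
\end{proof}

\subsection{The second step: paying only for the Euclidean diameter}

\begin{proof}[Proof of Proposition \ref{prop:step2}]
Let $Z\sim\rho$ have predictor $M$, and set $m=\tanh\theta=\nabla\Lambda(\theta)$. By \eqref{eq:dom} and the convexity of $\Lambda$, for every $x$,
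$$
\log\frac{\nu(x)}{\mu_\theta(x)}\le\langle\hth(x)-\theta,x\rangle-\Lambda(\hth(x))+\Lambda(\theta)\le\langle\hth(x)-\theta,x-m\rangle.
$$
Integrating with respect to $\rho$,
$$
\KL(\rho\Vert\mu_\theta)-\KL(\rho\Vert\nu)\le\EE\langle\hth(Z)-\theta,Z-M\rangle+\EE\langle\hth(Z)-\theta,M-m\rangle.
$$
Since $\EE[Z-M]=0$, Lemma \ref{lem:mart} bounds the first term on the right by $2b$. By the hypothesis on $\rho$, the second term is at most
$$
2r_1+r_2\,\EE\|M-m\|_2\le2r_1+r_2^2+\tfrac14\EE\|M-m\|_2^2\stackrel{\eqref{eq:chain}}{\le}2r_1+r_2^2+\tfrac12\KL(\rho\Vert\mu_\theta).
$$
The quantity $\KL(\rho\Vert\mu_\theta)$ is finite, so we may absorb the last term into the left-hand side.
\end{proof}

\section{Decomposition into tilts}

In this section we prove Theorem \ref{thm:tilt}. Fix $\delta\in(0,1]$. Let $X\sim\nu$ and $Y_i=\eta_iX_i$, where the $\eta_i$ are independent signs of mean $\delta$, independent of $X$.

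\begin{proposition}\label{prop:channel}
We have $\sum_iI(X_i;X_{-i}\mid Y_{<i})\le(1+1/\delta)\,\Rad(\nu)$.
\end{proposition}

\begin{proof}
Let $G_i=\EE[X_i\mid X_{-i}]=\tanh\partial_if(X)$ and $Q_i=\EE[X_i\mid Y_{<i}]$. Both take values in $(-1,1)$. The vector $Y_{<i}$ is a function of $X_{-i}$ and of independent noise, so
$$
\EE[X_i\mid X_{-i},Y_{<i}]=G_i,\qquad\EE[Y_i\mid X_{-i},Y_{<i}]=\delta G_i,\qquad\EE[G_i\mid Y_{<i}]=Q_i.
$$
In particular, the predictor of $Y$ is $\delta Q$. Apply Lemma \ref{lem:mart} to $Y$ with $c=1+\delta$. Since $\partial_if(X)$ depends only on $X_{-i}$,
\begin{align*}
(1+\delta)\Rad(\nu)\ge\EE\langle\nabla f(X),Y-\delta Q\rangle
&=\delta\sum_i\EE\bigl[(G_i-Q_i)\artanh G_i\bigr]\\
&=\delta\sum_i\EE\bigl[(G_i-Q_i)(\artanh G_i-\artanh Q_i)\bigr].
\end{align*}
Write $d(g\Vert q)$ for the relative entropy between two random signs with means $g$ and $q$. Then $(g-q)(\artanh g-\artanh q)=d(g\Vert q)+d(q\Vert g)\ge d(g\Vert q)$. It remains to note that $\EE\,d(G_i\Vert Q_i)=I(X_i;X_{-i}\mid Y_{<i})$.
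\end{proof}

\begin{remark}\label{rem:dtc}
For $\delta=1$ we have $Y=X$, and the proposition reads $\DTC(\nu)\le2\Rad(\nu)$. This is the reverse log-Sobolev inequality of \cite{Augeri21}, with an explicit constant.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:tilt}]
Take $\delta=\tanh\eps$. Given $X=x$, the probability that $Y=y$ is $e^{\eps\langle x,y\rangle}/(2\cosh\eps)^n$. So the law of $X$ given $Y$ is $\tau_{\eps Y}\nu$, and we let $\pi$ be the law of $\eps Y$. The entropy loss is
$$
H(Y)-H(Y\mid X)\le n\bigl(\log2-H(\eta_1)\bigr)=n(\eps\tanh\eps-\log\cosh\eps)\le n\eps^2/2.
$$
For each $i$, the chain rule and the independence of the noise give
$$
I(X_i;X_{-i}\mid Y)\le I\bigl((X_i,Y_i);(X_{-i},Y_{>i})\mid Y_{<i}\bigr)=I(X_i;X_{-i}\mid Y_{<i}).
$$
Therefore
$$
\int\TC(\tau_\theta\nu)\,d\pi(\theta)=\sum_iI(X_i;X_{<i}\mid Y)\le\sum_iI(X_i;X_{-i}\mid Y_{<i}),
$$
and Proposition \ref{prop:channel} finishes the proof.
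\end{proof}

\section{Mutual information across a cut}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Let $X\sim\nu$. For any decomposition, with label $Y$,
\begin{equation}\label{eq:tcid}
\int\TC(\nu_y)\,d\pi(y)=\sum_iH(X_i\mid Y)-H(X\mid Y)=\sum_iH(X_i\mid Y)-H(X)+I(X;Y).
\end{equation}
By subadditivity of entropy, this is at least $I(X_S;X_{S^c}\mid Y)$ for every $S$. Since
$$
I(X_S;X_{S^c})\le I(X;Y)+I(X_S;X_{S^c}\mid Y),
$$
the converse statement follows.

To construct the decomposition, first fix $S\subseteq[n]$. Given $X$, draw $Z$ from the conditional law of $X_{S^c}$ given $X_S$, and independently draw $Z'$ from the conditional law of $X_S$ given $X_{S^c}$. Then each of the pairs $(X_S,Z)$ and $(Z',X_{S^c})$ has the law of $(X_S,X_{S^c})$. As $Z$ and $Z'$ are conditionally independent given $X$,
\begin{equation}\label{eq:cut1}
I(X;Z,Z')\le I(X;Z)+I(X;Z')=I(X_S;Z)+I(X_{S^c};Z')=2I(X_S;X_{S^c}).
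\end{equation}
Using $Z$ to predict the coordinates in $S$, and $Z'$ to predict the others, we also get
\begin{equation}\label{eq:cut2}
\sum_iH(X_i\mid Z,Z')\le\sum_{i\in S}H(X_i\mid X_{S^c})+\sum_{i\in S^c}H(X_i\mid X_S).
\end{equation}

Now let $S$ be a uniformly random subset, independent of $X$, and take $Y=(S,Z,Z')$. Averaging \eqref{eq:cut1} gives $I(X;Y)\le2\Cut(\nu)$. Given $i\in S$, the sets $S^c$ and $S\setminus\{i\}$ have the same distribution. Hence, by the chain rule,
$$
\EE_S\sum_{i\in S}H(X_i\mid X_{S^c})=\EE_S\sum_{i\in S}H(X_i\mid X_{S\setminus\{i\}})\le\EE_SH(X_S).
$$
The same holds with $S$ and $S^c$ interchanged. Averaging \eqref{eq:cut2}, we obtain
$$
\sum_iH(X_i\mid Y)-H(X)\le\EE_S\bigl[H(X_S)+H(X_{S^c})-H(X)\bigr]=\Cut(\nu).
$$
By \eqref{eq:tcid}, the average total correlation is at most $3\Cut(\nu)$.
\end{proof}

The inequality $\Cut(\nu)\le\DTC(\nu)$ used in the introduction follows from the identity $I(X_S;X_{S^c})=H(X)-H(X_S\mid X_{S^c})-H(X_{S^c}\mid X_S)$ and the bound $H(X_S\mid X_{S^c})\ge\sum_{i\in S}H(X_i\mid X_{-i})$.

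\section{Lower bounds}

In this section we prove Theorem \ref{thm:sharp}. Divide $[n]$ into $k$ blocks of size $L$, and let $S_j(x)$ be the sum of the coordinates of $x$ in the $j$-th block. Note that $k\sqrt L=\sqrt{nk}$ and that the Hamming distance satisfies
\begin{equation}\label{eq:ham}
2d_H(x,x')\ge\sum_j|S_j(x)-S_j(x')|.
\end{equation}
We need two elementary estimates, which are proved in the appendix.

\begin{lemma}\label{lem:block}
Suppose that $d\nu\propto\exp\bigl(\sum_j\varphi(S_j)\bigr)d\mu$, where $|\varphi'|\le A/\sqrt L$ and $|\varphi''|\le A'/L$ on $\RR$. Then $\Comp(\nu)\le(A+2A')k$.
\end{lemma}

\begin{lemma}\label{lem:anti}
If $S$ is a sum of $L$ independent signs with arbitrary means, then $\EE|S|\ge\mathrm{Var}(S)/(4\sqrt L)$.
\end{lemma}

\subsection{Blocks which fluctuate too little}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(a)]
Let $\nu$ be the measure of Lemma \ref{lem:block} with $\varphi(z)=-A\sqrt{1+z^2/L}$. Then $\Comp(\nu)\le3Ak$. By the central limit theorem, as $L\to\infty$,
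$$
\frac1{\sqrt L}\int|S_j|\,d\nu\longrightarrow\frac{\EE\bigl[|g|e^{-A\sqrt{1+g^2}}\bigr]}{\EE\bigl[e^{-A\sqrt{1+g^2}}\bigr]},\qquad g\sim N(0,1).
$$
The limit tends to $0$ as $A\to\infty$. We can thus fix universal constants $A$ and $C\ge8A$ such that $\int|S_j|\,d\nu\le\sqrt L/16$ whenever $L\ge C$. Since $\varphi\le-A$ and $\int\varphi(S_j)\,d\mu\ge-\sqrt2A$, Jensen's inequality gives $\KL(\nu\Vert\mu)\le Ak\le n/8$.

Consider a decomposition with entropy loss at most $n/8$, so that $\int\KL(\nu_y\Vert\mu)\,d\pi\le n/4$. Let $m_y$ and $m_y'$ be the barycenters of $\nu_y$ and $\xi_y$. By \eqref{eq:chain} and Jensen's inequality, $\|m_y\|_2^2\le2\KL(\nu_y\Vert\mu)$. Also,
$$
\|m_y'\|_2^2\le\|m_y\|_2^2+2\|m_y-m_y'\|_1\le\|m_y\|_2^2+4\W(\nu_y,\xi_y).
$$
Hence $\int\|m_y'\|_2^2\,d\pi\le n/2+4W$. On the other hand, \eqref{eq:ham} and Lemma \ref{lem:anti} give
$$
2\W(\nu_y,\xi_y)\ge\frac{n-\|m_y'\|_2^2}{4\sqrt L}-\sum_j\int|S_j|\,d\nu_y.
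$$
Integrating over $y$ yields $2W\ge k\sqrt L/8-W/\sqrt L-k\sqrt L/16$. Therefore $3W\ge\sqrt{nk}/16$.
\end{proof}

\subsection{Blocks with a hidden magnetization}

Let $a=\lambda/\sqrt L\le\frac12$. Let $U=(U_1,\dots,U_k)$ be uniform in $[-a,a]^k$. Given $U$, let $X$ have independent coordinates, with mean $U_j$ in the $j$-th block. We take $\nu$ to be the law of $X$. Any decomposition of $\nu$ then defines a Markov chain $U\to X\to Y$. The next lemma shows that small tilts reveal little about $U$.

\begin{lemma}\label{lem:info}
For any decomposition $\nu=\int\tau_\theta\nu\,d\pi(\theta)$, with label $Y\sim\pi$, we have
$$
I(U;Y)\le2a^2\int\|\tanh\theta\|_2^2\,d\pi(\theta).
$$
\end{lemma}

\begin{proof}
Write $t=\tanh\theta$. Since $e^{\langle\theta,x\rangle}=\prod_i(1+x_it_i)\cosh\theta_i$, the law of $Y$ given $X=x$ is
$$
\frac{d\tau_\theta\nu}{d\nu}(x)\,d\pi(\theta)=\prod_i(1+x_it_i)\,d\pi'(\theta)
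$$
for a positive measure $\pi'$ that does not depend on $x$. This law has total mass $1$ for every $x\in\DC$. Averaging over $x\sim\mu$ shows that $\pi'$ is a probability measure, and by multilinearity
\begin{equation}\label{eq:one}
\int\prod_i(1+u_it_i)\,d\pi'(\theta)=1,\qquad\forall u\in\RR^n.
\end{equation}
Given $U$, let $u=\EE[X\mid U]\in[-a,a]^n$. The conditional law of $Y$ is $d\pi_u=\prod_i(1+u_it_i)\,d\pi'$. Differentiating \eqref{eq:one} in $u_i$ gives $\int\frac{t_i}{1+u_it_i}\,d\pi_u=0$. For $|z|\le\frac12$ we have $\log(1+z)\le\frac z{1+z}+2z^2$, so
$$
\KL(\pi_u\Vert\pi')=\sum_i\int\log(1+u_it_i)\,d\pi_u\le2a^2\int\|t\|_2^2\,d\pi_u.
$$
Finally, $I(U;Y)\le\EE\,\KL(\pi_u\Vert\pi')$ and $\EE\,\pi_u=\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
We first bound the complexity. Substituting $U_j=\tanh r$ shows that $\nu$ has the form considered in Lemma \ref{lem:block}, with
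$$
\varphi(z)=\log\int_{-r_0}^{r_0}e^{zr}(\cosh r)^{-L-2}\,dr,\qquad r_0=\artanh a\le2a.
$$
Here $\varphi'(z)$ and $\varphi''(z)$ are the mean and variance of a density on $[-r_0,r_0]$ whose negative logarithm has second derivative $(L+2)(1-\tanh^2r)\ge3L/4$. So $|\varphi'|\le2\lambda/\sqrt L$, and the Brascamp--Lieb variance inequality \cite{BrL} gives $0\le\varphi''\le4/(3L)$. Thus $\Comp(\nu)\le(2\lambda+8/3)k\le3k\lambda$.

For both kinds of decomposition in the statement, we have $I(U;Y)\le k$. For the first kind this is the data processing inequality, and for the second it is Lemma \ref{lem:info}. As the $U_j$ are independent, $\sum_jI(U_j;Y)\le k$.

Let $z_j(y)=\frac1L\int S_j\,d\xi_y$. The differential entropy of a real random variable $V$ is at most $\log(2e\,\EE|V|)$, and the differential entropy of $U_j$ given $Y$ equals $\log(2a)-I(U_j;Y)$. Taking $V=U_j-z_j(Y)$ and using the convexity of the exponential, we get
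$$
\sum_j\EE|U_j-z_j(Y)|\ge a\sum_je^{-1-I(U_j;Y)}\ge ka/e^2.
$$
Under a product measure, $S_j$ has variance at most $L$. It follows that $\int|S_j-Lz_j(y)|\,d\xi_y\le\sqrt L$ and that $\EE|S_j(X)-LU_j|\le\sqrt L$. By \eqref{eq:ham} and the triangle inequality,
$$
2W\ge\sum_j\Bigl(L\,\EE|U_j-z_j(Y)|-2\sqrt L\Bigr)\ge\sqrt{nk}\,(\lambda/e^2-2).
$$
For $\lambda\ge30$, the right-hand side is at least $\lambda\sqrt{nk}/15$.
\end{proof}

\section{Appendix: proofs of auxiliary results}

\begin{proof}[Proof of Lemma \ref{lem:mart}]
Given $Z$, let $\sigma_1,\dots,\sigma_n$ be independent signs with means $(Z_i-M_i)/c$. For every nonempty $T\subseteq[n]$,
$$
\EE\prod_{i\in T}\sigma_i=c^{-|T|}\,\EE\prod_{i\in T}(Z_i-M_i)=0,
$$
as one sees by conditioning on $Z_{<\max T}$. Hence $\sigma\sim\mu$. Since $Z-M=c\,\EE[\sigma\mid Z]$, the claim follows from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
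For $v,v'\in K$, Khintchine's inequality gives
$$
b\ge\EE\max(\langle v,\sigma\rangle,\langle v',\sigma\rangle)=\tfrac12\EE|\langle v-v',\sigma\rangle|\ge\tfrac14\|v-v'\|_2.
$$
For the second claim we may assume $b>0$, and we use two published results. Write $w(T)=\EE\sup_{v\in T}\langle v,\Gamma\rangle$.
\begin{itemize}
\item By the theorem of Bednorz and Lata{\l}a \cite[Theorem 1.1]{BL}, a set $K$ of Rademacher width $b$ is contained in $C_1bB_1+T$ for some set $T$ with $w(T)\le C_1b$.
\item By Sudakov's inequality \cite[Theorem 3.18]{LT}, for every $r>0$ the set $T$ can be covered by at most $\exp(C_2^2w(T)^2/r^2)$ Euclidean balls of radius $r$.
\end{itemize}
Here $C_1$ and $C_2$ are universal constants. With $r=C_1C_2b/\sqrt t$, we see that $K$ is covered by at most $e^t$ translates of $C_1bB_1+rB_2$. Assigning each point of $K$ to one translate containing it proves the lemma, with $C_0=2C_1\max(1,C_2)$.
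\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:block}]
Let $J_j$ be the $j$-th block and let $i\in J_j$. By the mean value theorem, $\partial_if(x)=\varphi'(\zeta)$ for some $\zeta$ with $|\zeta-S_j(x)|\le2$. So $|\partial_if(x)-\varphi'(S_j(x))|\le2A'/L$, and
$$
\max_{v\in K\cup\{0\}}\langle v,\Gamma\rangle\le\frac A{\sqrt L}\sum_j\Bigl|\sum_{i\in J_j}\Gamma_i\Bigr|+\frac{2A'}L\|\Gamma\|_1.
$$
The expectation of the right-hand side is at most $(A+2A')k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:anti}]
We may assume $V=\mathrm{Var}(S)>0$. Let $T=S-S'$, where $S'$ is an independent copy of $S$. Then $T$ is a sum of independent symmetric variables with values in $\{0,\pm2\}$. Hence $\EE T^2=2V$ and $\EE T^4\le3(2V)^2+8V\le20VL$. By H\"older's inequality,
$$
2\EE|S|\ge\EE|T|\ge\frac{(\EE T^2)^{3/2}}{(\EE T^4)^{1/2}}\ge\frac{2V}{\sqrt{10L}},
$$
which implies the claim.
\end{proof}

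\end{document}
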